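# Noetherian approximation of higher and derived Artin stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasi-compact and quasi-separated Artin $n$-stack, for any finite $n$, is an inverse limit of noetherian Artin $n$-stacks along affine morphisms. This holds for classical, derived and spectral stacks, and relative to any base of the same kind. The main step is an elementary theorem on invariant subrings, proved using generic freeness.

## 1. Introduction

### Known results

An *approximation* of $X$ is an affine morphism $X\to X_0$ with $X_0$ of finite presentation over $\mathbb Z$. Approximations of quasi-compact and quasi-separated (qcqs) objects were constructed:

- for schemes by Thomason and Trobaugh [TT];
- for algebraic spaces by Conrad, Lieblich and Olsson [CLO] and by Rydh [R1];
- for algebraic stacks "of approximation type", in relative form and with control of many properties, by Rydh [R1, Theorem D];
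- for all algebraic 1-stacks by Rydh [R3, Theorem A], building on [R2].

The last is the strongest previous result that I know. Its proof uses étale dévissage and Raynaud–Gruson purity. In spectral geometry, Lurie proves relative limit theorems for Deligne–Mumford stacks [SAG, §4.4]. I know of no earlier absolute approximation theorem for Artin $n$-stacks with $n\ge2$, or for derived Artin stacks.

### Conventions

We work in one of three settings, *classical*, *derived* or *spectral*. A ring is accordingly an ordinary commutative ring, an animated ring, or a connective $\mathbb E_\infty$-ring. Let $\Bbbk$ be the initial ring, that is, $\mathbb Z$ or the sphere spectrum.

A map $A\to B$ is *flat* if it is flat on $\pi_0$ and $\pi_jB=\pi_jA\otimes_{\pi_0A}\pi_0B$ for all $j$. It is *smooth* if it is flat and smooth on $\pi_0$. A *smooth cover* is a smooth surjection. Stacks are hypercomplete sheaves of spaces for the smooth topology. In the first two settings these are the étale hypersheaves.

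As in [P, §1.2], the $0$-*geometric* stacks are the affines. A morphism is $n$-*representable* if its fibres over affines are $n$-geometric. For $n\geq1$, a stack is $n$-*geometric* if its diagonal is $(n-1)$-representable and it has a smooth cover by an affine. Smooth covers of stacks are defined inductively on charts.

A *qcqs Artin stack* is a stack that is $n$-geometric for some $n$. These are the higher Artin stacks that are quasi-compact together with all their iterated diagonals. In the classical setting, the 1-truncated ones are the usual qcqs algebraic stacks. We write $X_{\rm cl}$ for the restriction of $X$ to ordinary rings.

A map $A\to B$ is *almost of finite presentation* (afp) if, for every $d$, the functor $\operatorname{Map}_A(B,-)$ commutes with filtered colimits of $d$-truncated algebras. For stacks the condition is imposed on smooth affine covers. **In the classical setting, afp means of finite presentation.** If $A$ is noetherian, then $B$ is afp exactly when $\pi_0B$ is a finitely generated $\pi_0A$-algebra and every $\pi_jB$ is a finitely generated $\pi_0B$-module ([HA, 7.2.4.31], [DAG, 3.1.5]).

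We use two lists of properties from [R1].

- **(PA)** Affine; quasi-affine; representable; separated; locally separated; having separated, locally separated, unramified, quasi-finite, affine or quasi-affine diagonal; having finite, abelian or tame inertia.
- **(PC)** Closed immersion; immersion; monomorphism of finite type; unramified; quasi-finite; finite; proper with finite diagonal.

A morphism of classical higher stacks has one of these properties if it is 1-truncated and its base changes to affine schemes have the property.

### The new result

**Theorem A.** *In any of the three settings, let $f\colon X\to S$ be a morphism of qcqs Artin stacks. Then $X=\varprojlim X_\lambda$ for a directed inverse system of qcqs Artin stacks, afp over $S$, with affine transition maps. The system can be chosen so that the following hold.*

1. *If $f_{\rm cl}$ is of finite type, the transition maps are closed immersions. If $f$ is affine and integral on $\pi_0$, the maps $X_\lambda\to S$ and the transition maps are finite.*
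2. *If $f_{\rm cl}$ is $n$-truncated ($n\ge0$), or has a property in (PA) or (PC), the same holds for every $(X_\lambda\to S)_{\rm cl}$.*
3. *If $X_{\rm cl}$ is $n$-truncated ($n\geq 0$), has a property in (PA) over $\mathbb Z$, or is a scheme, the same holds for every $(X_\lambda)_{\rm cl}$.*

*In particular, every qcqs Artin stack is affine over one that is afp over $\Bbbk$.*

For classical 1-stacks this recovers [R1, Theorem D] and [R3, Theorem A]. Neither is used in the proof. The proof also works with "étale" in place of "smooth" throughout, which gives the theorem for higher Deligne–Mumford stacks.

**Corollary B.** *On a qcqs Artin stack, every discrete quasi-coherent sheaf is a filtered colimit of finitely presented ones. In the derived and spectral settings, every connective quasi-coherent complex is a filtered colimit of connective almost perfect complexes.*

Section 7 shows that approximation fails for $n=\infty$. We do not claim that the $X_\lambda$ have perfect cotangent complexes, and we do not treat spectral stacks with non-flat atlases.

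### Method

We present $X$ by a simplicial affine scheme, following Pridham [P]. As in [R3], the problem is to find an approximation of the atlas whose two pullbacks agree. We solve it in Theorem 3.2 by adjoining the coefficients of a coaction with respect to a basis. That device goes back to Serre, and it is used for pure morphisms in [R2, R3]. The new observation is that it can be applied one stratum at a time, on strata that need not be invariant. This removes the need for both purity and étale dévissage.

## 2. Hypergroupoids

For a simplicial object $U$ and a subcomplex $L\subset\Delta^p$, let $U(L)$ be the limit of $U$ over the faces of $L$. We have *horn maps* $U_p\to U(\Lambda^p_i)$ for $p\geq1$, *boundary maps* $\mu_p\colon U_p\to U(\partial\Delta^p)$, and *vertex maps* $U_p\to U_0$.

An *$m$-hypergroupoid* is a simplicial object whose horn maps are smooth covers, and are equivalences for $p>m$. Its terms are affine unless stated otherwise. An *$N$-partial* hypergroupoid is defined in the same way, using only degrees $\le N$. A map $U\to V$ is *cartesian* if $U_p\simeq V_p\times_{V_0}U_0$ for every vertex of every $\Delta^p$. We write $|U|$ for the realization in stacks.

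We use the following standard facts. For (F1) and (F2) see [TV, §§1.3.3–1.3.4] and [P, §1.2]. For (F3) see [P, §§1.1, 1.3] or [SAG, §A.5]. Fact (F4) is [HTT, 6.1.3.9].

- **(F1)** The classes of $n$-representable morphisms and of smooth covers are stable under composition and base change, and are local on the target. The $n$-geometric stacks are closed under finite limits.
- **(F2)** A stack with an $(n-1)$-representable smooth cover by an affine is $n$-geometric.
- **(F3)** If the relative boundary maps of $U\to V$ are effective epimorphisms, then $|U|\simeq|V|$. If its relative horn maps are effective epimorphisms, then realization preserves pullbacks along $U\to V$.
- **(F4)** If $U\to V$ is cartesian, then $U_0\simeq |U|\times_{|V|}V_0$.

In particular, a cartesian map of simplicial affines realizes to an affine morphism.

**Lemma 2.1.** *Let $U,V$ be simplicial affines, possibly partial.*

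*(a) If the horn maps of $U$ in degrees $<p$ are smooth covers, so is the projection $U(\Lambda^p_i)\to U_0$ at the vertex $i$. Hence the vertex maps of a hypergroupoid are smooth covers.*

*(b) If $U\to V$ is cartesian in degrees $<p$, then $U(\Lambda^p_i)\simeq V(\Lambda^p_i)\times_{V_0}U_0$, using the vertex $i$.*

*(c) $U$ is an $m$-hypergroupoid if and only if its vertex maps are flat and $U_{\rm cl}$ is an $m$-hypergroupoid.*

*Proof.* (a) Build $\Lambda^p_i$ from $\{i\}$ by attaching the faces containing $i$ in order of dimension. Each is attached along a horn.

(b) The object $U(\Lambda^p_i)$ is the limit of $U$ over the poset of proper faces containing $i$. This poset has a least element, so it is contractible, and the limit commutes with the base change.

(c) Necessity follows from (a). For sufficiency use induction on $p$. By (a), both $U_p$ and $U(\Lambda^p_i)$ are flat over $U_0$. A map between flat algebras is a smooth cover, or an equivalence, as soon as it is one on $\pi_0$. ∎

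**Lemma 2.2.** *Consider $m$-hypergroupoids whose terms are spectra of $d$-truncated rings, and let $N\ge m+d+2$. Restriction is an equivalence from their $\infty$-category to that of the $N$-partial ones. In the classical setting, $\mu_p$ is an isomorphism for $p\geq m+2$.*

*Proof.* Compute all limits among spectra of $d$-truncated rings. By Lemma 2.1(a), this does not change the notion of hypergroupoid. Mapping spaces are now $d$-truncated, so $\mu_m$ is $d$-truncated.

A horn map factors as
$$U_p\xrightarrow{\mu_p}U(\partial\Delta^p)\to U(\Lambda^p_i),$$
where the second arrow is a base change of $\mu_{p-1}$. Thus for $p>m$, the map $\mu_p$ is a section of a base change of $\mu_{p-1}$. A section of a $j$-truncated map is $\max(j-1,-2)$-truncated. So $\mu_p$ is an equivalence for $p\ge m+d+2$, and hypergroupoids are $N$-coskeletal.

Conversely, the coskeleton of an $N$-partial hypergroupoid has $\mu_p$ invertible for all $p\ge N$. By the factorization, its horn maps are equivalences for $p>N$. ∎

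The next result is due to Pridham [P, §4]. We include a proof that covers all our settings.

**Proposition 2.3.** *(a) If $U$ is an $m$-hypergroupoid, then $|U|$ is $m$-geometric and $U_0\to|U|$ is a smooth cover.*

*(b) If $W$ is a hypergroupoid and $X$ is a qcqs Artin stack, then every morphism $X\to|W|$ is the realization of a map of hypergroupoids $U\to W$.*

*Proof.* (a) If $m=0$, then $U$ is constant. For $m>0$ consider the décalage $DU$, with $(DU)_p=U_{p+1}$ and $|DU|\simeq U_0$. The relative horn maps of $DU\to U$ in degree $p$ are horn maps of $U$ in degree $p+1$. So $DU\times_UU_0$ is an $(m-1)$-hypergroupoid with zeroth term $U_1$. By (F3) its realization is $U_0\times_{|U|}U_0$. By induction, this is an $(m-1)$-representable smooth cover of $U_0$. Now apply (F1) and (F2).

(b) For some $m$ and $n$, the object $Z=X\times_{|W|}W$ is an $m$-hypergroupoid of $n$-geometric stacks, and $|Z|=X$. If $n>0$, we construct an $(m+1)$-hypergroupoid $Z'\to Z$ of $(n-1)$-geometric stacks with the same realization. Iterating this proves (b).

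Choose affine smooth covers $T_r\to Z_r$ for $r\le m$, and put
$$Z'_p=Z_p\times_{\prod_\sigma Z_r}\prod\nolimits_\sigma T_r ,$$
where $\sigma$ runs over all monotone maps $[r]\to[p]$ with $r\le m$. For $L\subset\Delta^p$, the map
$$Z'_p\to Z'(L)\times_{Z(L)}Z_p$$
is a base change of the product of the maps $T_r\to Z_r$ over those $\sigma$ that do not lie in $L$. It is therefore an $(n-1)$-representable smooth cover. It is an equivalence if $L$ is a horn and $p>m+1$. So $Z'$ is an $(m+1)$-hypergroupoid, and $|Z'|\simeq|Z|$ by (F3).

For $p\le m$, the projection $Z'_p\to T_p$ at $\sigma=\mathrm{id}$ is $(n-1)$-representable. For $p>m$, so is $Z'_p\to Z'(\Lambda^p_0)$. By induction on $p$, every $Z'_p$ is $(n-1)$-geometric. ∎

## 3. Invariant subrings

In this section all rings are ordinary. A statement holds for *large* $A'\subset A$ if it holds for all finitely generated subrings containing some fixed finite set. We will impose only finitely many such statements.

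Let $u\colon A\to B$ be flat and of finite presentation, with a chosen finite generating set $b\subset B$. For a subring $A'\subset A$, put
$$u[A']:=u(A')[b]\subset B.$$

**Lemma 3.1.** *(a) For large $A'$, the ring $u[A']$ is flat over $A'$, and $A''\otimes_{A'}u[A']=u[A'']$ for every ring $A'\subset A''\subset A$.*

*(b) Let $v\colon A\to C$ be another such algebra, and let $w\colon B\to C$ satisfy $wu=v$. For large $A'$ we have $w(u[A'])\subset v[A']$. If $w$ is faithfully flat, then $w^{-1}(v[A'])=u[A']$ for large $A'$.*

*Proof.* (a) Choose finitely many defining relations among the generators $b$. For large $A'$ they define a flat $A'$-algebra $B'$ with $A\otimes_{A'}B'=B$ [EGA, 11.2.6]. By flatness, $A''\otimes_{A'}B'$ embeds in $B$. Its image is $u[A'']$.

(b) The inclusion only requires $w(b)\subset v[A']$. If $w$ is faithfully flat, then so is $B'=u[A']\to C'=v[A']$ for large $A'$ [EGA, 8.10.5, 11.2.6]. Hence $B/B'\to(B/B')\otimes_{B'}C'=C/C'$ is injective. ∎

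Now let $\operatorname{Spec}A^\bullet$ be a hypergroupoid, and write $A,B,C$ for $A^0,A^1,A^2$. Denote the maps induced by vertices and edges by
$$v_i\colon A\to A^p,\qquad e_{ij}\colon B\to A^p .$$
For $p=1$ write $s=v_0$ and $t=v_1$, so that $e_{ij}s=v_i$ and $e_{ij}t=v_j$. Choose a finite set $b$ that generates $B$ over both $s(A)$ and $t(A)$. Call $A'\subset A$ *invariant* if $s[A']=t[A']$.

**Theorem 3.2.** *Every finite subset of $A$ lies in a finitely generated invariant subring.*

*Proof.* Fix a finitely generated $A_0\subset A$ satisfying Lemma 3.1(a) for $s$, and put $B_0=s[A_0]$. From now on, large subrings contain $A_0$ and the given finite set, and satisfy $t(A_0)\subset s[A']$. Put
$$Q(A')=B/s[A']=(A/A')\otimes_{A_0}B_0 .$$
This is an $s[A']$-module, so $A_0$ acts on it through $t$ as well as through $s$.

For $g\in A_0$, let $Q_g(A')=Q(A')[1/s(g)]$ and
$$\Sigma_g(A')=\ker\bigl(B\to Q_g(A')\bigr).$$
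The set $\Sigma_g(A')$ is the preimage of the subring $s(A'_g)[b]\subset B_{s(g)}$. So it is a subring of $B$, it increases with $A'$, and it depends only on $A'_g\subset A_g$.

**Step 1: a transitivity property.** Let
$$H=B\otimes_{t,A,s}B=B\otimes_{t,A_0}B_0,$$
and let $\rho\colon B\to H$ be the map $y\mapsto1\otimes y$. Thus $\rho(s(a)\beta)=t(a)\otimes\beta$ for $a\in A$ and $\beta\in B_0$. We claim that for large $A'$, and all $g\in A_0$ and $a\in A$,
$$t(a)\in\Sigma_g(A')\ \Longrightarrow\ \rho(t(a))\text{ maps to }0\text{ in }Q_g(A')\otimes_{t,A_0}B_0. \tag{1}$$

Regard $H$ as an $A$-algebra through $s\otimes1$, generated by $b\otimes1$ and $1\otimes b$. The subring $H'$ attached to $A'$ is the image of $s[A']\otimes_{t,A_0}B_0$. Hence $H/H'=Q(A')\otimes_{t,A_0}B_0$.

The horn map $w=(e_{01},e_{12})\colon H\to C$ is faithfully flat. By Lemma 3.1, for large $A'$ we have $w^{-1}(v_0[A'])=H'$ and $e_{02}(s[A'])\subset v_0[A']$. If $s(g)^kt(a)\in s[A']$, then
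$$w\bigl(s(g)^k\otimes t(a)\bigr)=e_{02}\bigl(s(g)^kt(a)\bigr)\in v_0[A'].$$
So $s(g)^k\otimes t(a)\in H'$, which proves (1).

**Step 2: a stratification.** Let $I\subset A_0$ be an ideal and $f\in A_0$. Call $(I,f)$ *good* if there is a family $(\beta_j)$ in $B_0$ such that
$$\bigoplus\nolimits_jT_f\to T_f\otimes_{A_0}B_0,\qquad (x_j)\mapsto\sum x_j\otimes\beta_j \tag{2}$$
is bijective for every $A_0$-module $T$ killed by a power of $I$.

If $I\ne A_0$, then $(I,f)$ is good for some $f\notin I$. To see this, let $\mathfrak p$ be a minimal prime of $I$. By generic freeness [EGA, 6.9.2], there is $f\notin\mathfrak p$, lying in all other minimal primes of $I$, such that $(B_0/\mathfrak pB_0)_f$ is free over $(A_0/\mathfrak p)_f$. Choose $\beta_j\in B_0$ mapping to a basis. Then (2) is bijective for modules killed by $\mathfrak p$. Both sides of (2) are exact in $T$, and $T_f$ is killed by a power of $\mathfrak p$. So $(I,f)$ is good.

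Since $A_0$ is noetherian, we obtain $f_1,\dots,f_r$ generating the unit ideal such that each pair $\bigl((f_1,\dots,f_{i-1}),f_i\bigr)$ is good.

**Step 3: induction over the strata.** We construct, for each $i$, a large $A'$ with
$$t(A')\subset\Sigma_g(A')\quad\text{for all }g\in\{f_1,\dots,f_i\}. \tag{$*_i$}$$
The condition is empty for $i=0$. Suppose that $A'$ satisfies $(*_{i-1})$. Put $I=(f_1,\dots,f_{i-1})$ and $f=f_i$, and choose $(\beta_j)$ as in (2).

Let $a$ run over a finite set of ring generators of $A'$. By $(*_{i-1})$, the class of each $t(a)$ in $(A/A')\otimes_{A_0}B_0$ is killed by $I^e$, for some $e\geq1$. By flatness it lies in $T\otimes_{A_0}B_0$, where $T\subset A/A'$ is the submodule of elements killed by $I^e$. Surjectivity of (2) gives an integer $k$ and elements $a_j\in A$, almost all zero, with
$$I^ea_j\subset A',\qquad s(f)^kt(a)-\sum\nolimits_js(a_j)\beta_j\in s[A']. \tag{3}$$

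Let $A''$ be obtained from $A'$ by adjoining all the $a_j$, for all the generators $a$. Fix $g\in\{f_1,\dots,f_i\}$. Then
$$t(A')\subset\Sigma_g(A''). \tag{4}$$
For $g=f$ this follows from (3), and otherwise from $(*_{i-1})$.

Regard $M=Q_g(A'')$ as an $A_0$-module **through $t$**. For a fixed generator $a$, let $x_j\in M$ be the class of $t(a_j)$. Since $I^ea_j\subset A'$, (4) gives $I^ex_j=0$.

Now apply $\rho$ to the relation in (3), and map to $M\otimes_{A_0}B_0$. The element $\rho(t(a))$ maps to zero, by (4) and by (1) applied to $A''$. The ring $\rho(s[A'])$ consists of sums of elements $t(a')\otimes\beta$ with $a'\in A'$, so it maps to zero by (4). Therefore
$$\sum\nolimits_jx_j\otimes\beta_j=0\quad\text{in }M\otimes_{A_0}B_0 .$$
By flatness this equation holds with $M$ replaced by its submodule of elements killed by $I^e$. Injectivity of (2) shows that each $x_j$ is killed by a power of $t(f)$.

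Thus there is one integer $l$ such that $t(f^la_j)\in\Sigma_g(A'')$ for all $a$, $j$ and $g$. Let $A'''$ be obtained from $A'$ by adjoining all the $f^la_j$. Together with (4), this gives
$$t(A''')\subset\Sigma_g(A'').$$
Moreover $A'''_g=A''_g$. For $g=f$ this is clear. For the other $g$, both rings equal $A'_g$, because $g^ea_j\in A'$. So $\Sigma_g(A''')=\Sigma_g(A'')$, and $A'''$ satisfies $(*_i)$.

The $f_i$ generate the unit ideal, so $(*_r)$ says that $t(A')\subset s[A']$. Hence $t[A']\subset s[A']$.

**Step 4: the reverse inclusion.** We show that any large $A'$ with $t(A')\subset s[A']$ is invariant. This largeness condition does not depend on Step 3, so it can be imposed at the outset.

Let $D=C\otimes_{e_{02},B}A$, where $B\to A$ is the codegeneracy. Then $v_0=v_2$ as maps $A\to D$. The horn condition for $\Lambda^2_0$ shows that $e_{01}\colon B\to D$ is a smooth cover. Regard $D$ as an $A$-algebra through $v_1=e_{01}t=e_{12}s$. By Lemma 3.1, for large $A'$,
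$$e_{12}(s[A'])\subset v_1[A'],\qquad e_{01}^{-1}(v_1[A'])=t[A'].$$
For $a\in A'$ we have $e_{01}(s(a))=e_{12}(t(a))\in v_1[A']$. Hence $s(a)\in t[A']$. ∎

**Proposition 3.3.** *Let $U=\operatorname{Spec}A^\bullet$ be a classical $m$-hypergroupoid. There is a cartesian map $U\to V=\operatorname{Spec}R^\bullet$ to an $m$-hypergroupoid of finite type over $\mathbb Z$. For $p\le m+2$ we may take $R^p$ to be a subring of $A^p$ containing a prescribed finite set.*

*Proof.* Put $N=m+2$. For each $p\le N$, choose a finite set that generates $A^p$ over every $v_i(A)$. Use the empty set for $p=0$ and $b$ for $p=1$. Let $A'$ be large and invariant. For $i<j$, Lemma 3.1(b) gives
$$v_j(A')=e_{ij}t(A')\subset e_{ij}(s[A'])\subset v_i[A'],$$
and likewise $v_i(A')\subset v_j[A']$. So $R^p:=v_i[A']$ is independent of $i$. For large $A'$ it contains the prescribed set.

A monotone map $\theta\colon[p]\to[q]$ induces a map $A^p\to A^q$ taking $v_0$ to $v_{\theta(0)}$. By Lemma 3.1(b) this map takes $R^p$ into $R^q$. We obtain an $N$-partial simplicial scheme $V_{A'}$. By Lemma 3.1(a), the maps $U\to V_{A''}\to V_{A'}$ are cartesian in degrees $\leq N$ for every finitely generated invariant $A''\supset A'$.

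By Lemma 2.1(b), the horn maps of $V_{A''}$ and of $U$ are the base changes of those of $V_{A'}$ to $A''$ and to $A$. By Theorem 3.2, $A$ is the directed union of the $A''$. Smoothness, surjectivity and being an isomorphism descend through such limits [EGA, 8.10.5, 17.7.8]. So some $V_{A''}$ is an $N$-partial $m$-hypergroupoid.

Extend it, together with the map from $U$, by Lemma 2.2. In degrees $>N$ all horn maps are isomorphisms. The extended map is therefore cartesian, by Lemma 2.1(b) and induction. ∎

With Proposition 2.3 and (F4), this already proves that every classical qcqs higher Artin stack has an approximation.

## 4. Derived and spectral structure

A cosimplicial module $M$ over a cosimplicial ring $R$ is *cartesian* if $M^p=M^0\otimes_{R^0}R^p$ for every vertex. The next lemma adapts [LM, 15.4].

**Lemma 4.1.** *Let $\operatorname{Spec}R$ be a classical hypergroupoid with $R^0$ noetherian. Every cartesian $R$-module $M$ is the directed union of its degreewise finitely generated cartesian submodules.*

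*Proof.* For a finitely generated submodule $L\subset M^0$, put
$$L^\flat=\ker\bigl(M^0\xrightarrow{t}M^1/s^*L\bigr).$$
Applying the codegeneracy gives $L^\flat\subset L$, so $L^\flat$ is finitely generated. The $L^\flat$ exhaust $M^0$.

Base change the displayed kernel along the flat map $u$, where $u$ is $s$ or $t$. The target becomes a module over $R^1\otimes_{t,R^0,u}R^1$. This is the ring of the horn $\Lambda^2_1$ or $\Lambda^2_2$ respectively, so $R^2$ is faithfully flat over it. In both cases we obtain
$$u^*L^\flat=\{y\in M^1: e_{12}(y)\in v_0^*L\}.$$
Hence $s^*L^\flat=t^*L^\flat$. It follows that $v_i^*L^\flat\subset M^p$ is independent of $i$, and these modules form a cartesian submodule. ∎

**Theorem 4.2.** *Let $W$ be a hypergroupoid whose terms are afp over $\Bbbk$, and let $X$ be a qcqs Artin stack. Every morphism $X\to|W|$ factors as $X\to|V|\to|W|$, where the first map is affine and $V$ is a hypergroupoid whose terms are afp over $\Bbbk$.*

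*Proof.* By Proposition 2.3, the morphism comes from a map $K\to A$ of cosimplicial rings whose spectra are $m$-hypergroupoids, with $W=\operatorname{Spec}K$. All constructions below are made degreewise, in cosimplicial $K$-algebras.

We construct compatible maps $R_k\to\tau_{\le k}A$, for $k\ge0$, such that:

- $R_k$ is $k$-truncated and degreewise afp over $\Bbbk$;
- $\operatorname{Spec}R_k$ is an $m$-hypergroupoid;
- $\tau_{\le k-1}R_k\simeq R_{k-1}$ for $k\geq1$.

For $k=0$, apply Proposition 3.3 to $\pi_0A$, requiring $R_0^p$ to contain the image of $\pi_0K^p$ for $p\le m+2$. By Lemma 2.2, the factorization $\pi_0K\to R_0\to\pi_0A$ extends to all degrees. In the classical setting this finishes the proof.

Let $k\ge1$, and put
$$E=R_{k-1}\times_{\tau_{\le k-1}A}\tau_{\le k}A,\qquad M=\pi_kE=\pi_kA .$$
Then $E$ is $k$-truncated and $\tau_{\le k-1}E=R_{k-1}$. The module $M$ is cartesian over $\pi_0A$, and hence over $R_0$. So $\operatorname{Spec}E$ is an $m$-hypergroupoid, by Lemma 2.1(c). Write $M=\bigcup M_i$ as in Lemma 4.1.

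*The Postnikov invariant.* We recall a functorial form of the usual construction (compare [HA, §7.4.1]). For a discrete $R_0$-module $M'$, put
$$T(M')=\tau_{\le k+1}\operatorname{Sym}_{R_0}(M'[k+1]),$$
where $\operatorname{Sym}$ is the free algebra functor of the setting. The symmetric powers of degree at least two are $(k+2)$-connective; for animated rings see [SAG, §25.2.4]. So the only homotopy groups of $T(M')$ are $R_0$ in degree $0$ and $M'$ in degree $k+1$.

Let $T=\tau_{\le k+1}(R_{k-1}\otimes_ER_0)$. The fibre of $R_0\to R_{k-1}\otimes_ER_0$ is $M[k]\otimes_ER_0$, which is $k$-connective with $\pi_k=M$. Hence the only homotopy groups of $T$ are $\pi_0=R_0$ and $\pi_{k+1}=M$. Comparing the fibres of $E\to R_{k-1}$ and $R_0\to T$ gives
$$E\simeq R_{k-1}\times_TR_0 .$$
The $R_0$-linear map $M[k+1]=\tau_{\ge k+1}T\to T$ induces an equivalence $T(M)\simeq T$. Thus $T=\varinjlim T(M_i)$ as $R_0$-algebras.

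*Descending the invariant.* Restrict to the finite category $J=\Delta_{\le m+k+2}$. For $J$-diagrams of rings $F$ and $G$, the space $\operatorname{Map}(F,G)$ is the totalization of
$$[q]\mapsto\prod_{j_0\to\dots\to j_q}\operatorname{Map}(F(j_0),G(j_q)).$$
These products are finite, and a totalization of $(k+1)$-truncated spaces is computed by a fixed finite limit. So if $F$ is degreewise afp, then $\operatorname{Map}(F,-)$ commutes with filtered colimits of $(k+1)$-truncated diagrams.

Apply this to $F=R_{k-1}$ and to $F=K$. It follows that, over $J$, the $K$-algebra map $R_{k-1}\to T$ factors through some $T(M_i)$. Define, over $J$,
$$R_k=R_{k-1}\times_{T(M_i)}R_0\longrightarrow E .$$
This is $k$-truncated, with $\tau_{\le k-1}R_k=R_{k-1}$ and $\pi_kR_k=M_i$. By Lemma 2.1(c), its spectrum is a partial $m$-hypergroupoid.

Lemma 2.2, with $d=k$, extends the factorization $\tau_{\le k}K\to R_k\to E$ to all degrees. It also shows that $\tau_{\le k-1}R_k\to R_{k-1}$ is an equivalence in all degrees. The ring $R_k^0$ is afp by the noetherian criterion. So is each $R_k^p$, being smooth over $R_k^0$. This completes the induction.

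Finally let $R=\varprojlim R_k$, which maps to $\varprojlim\tau_{\leq k}A=A$. Since $\tau_{\le k}R=R_k$, the ring $R$ is degreewise afp, and $V=\operatorname{Spec}R$ is a hypergroupoid by Lemma 2.1(c). For each vertex, $R^p\otimes_{R^0}A^0\to A^p$ is a map of flat $A^0$-algebras that is bijective on $\pi_0$. It is therefore an equivalence. So $\operatorname{Spec}A\to V$ is cartesian, and $X\to|V|$ is affine. ∎

## 5. Approximation of sheaves and algebras

Let $X$ be a qcqs Artin stack. Fix a smooth cover $\operatorname{Spec}A\to X$, and write $F(A)$ for the module attached to a quasi-coherent complex $F$. We use the usual t-structure, for which smooth pullback is t-exact and Postnikov towers converge.

In the classical setting, read "sheaf" for "complex", "finitely presented" for "almost perfect", and "(co)kernel" for "(co)fibre", and take $k=0$.

**Lemma 5.1.** *Given finitely many elements of $\pi_kF(A)$, there is a $k$-connective almost perfect complex $P$ on $X$ and a map $P\to F$ such that the image of $\pi_kP(A)$ contains them.*

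*Proof.* By Theorem 4.2 with $W=\operatorname{Spec}\Bbbk$, there is an affine map $h\colon X\to Y=|V|$ with $V$ degreewise afp. Put $F'=\tau_{\ge k}h_*F$. By Lemma 4.1, each $\pi_jF'$ is the union of its coherent subsheaves.

Let $G\subset\pi_kF'$ be coherent. We construct compatible maps $P_j\to\tau_{\le j}F'$, where $P_j$ has coherent homotopy sheaves concentrated in degrees $k,\dots,j$. Start with $P_k=G[k]$.

The space $\operatorname{Map}(P_j,-)$ is the totalization of the mapping spaces on the $V_p$. It therefore commutes with filtered colimits of $(j+2)$-truncated objects. So the composite
$$P_j\to\tau_{\le j}F'\to(\pi_{j+1}F')[j+2]$$
factors through $G'[j+2]$ for some coherent $G'\subset\pi_{j+1}F'$. Let $P_{j+1}$ be the fibre of $P_j\to G'[j+2]$. It maps to $\tau_{\le j+1}F'$, and $\tau_{\le j}P_{j+1}=P_j$.

The limit $P_G=\varprojlim P_j$ is $k$-connective and almost perfect. It maps to $h_*F$, and $\pi_kP_G=G$. In the classical setting simply take $P_G=G$.

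As $G$ grows, the images of the maps $\pi_k(h^*P_G)\to\pi_kF$ form a directed family that exhausts $\pi_kF$, because $h$ is affine. Take $P=h^*P_G$ with $G$ large. ∎

**Proposition 5.2.** *Every connective quasi-coherent algebra $\mathcal A$ on $X$ is a directed colimit of afp algebras $\mathcal A_\lambda$. If $\pi_0\mathcal A$ is a quotient of $\pi_0\mathcal O_X$, we can take every $\pi_0\mathcal A_\lambda$ to be such a quotient. If $\pi_0\mathcal A$ is integral over $\pi_0\mathcal O_X$, we can take every $\pi_0\mathcal A_\lambda$ to be finite.*

*Proof.* Let $\mathcal J$ be the $\infty$-category of maps $\mathcal A'\to\mathcal A$ with $\mathcal A'$ afp. It is essentially small and has finite colimits, so it is filtered. We show that
$$\varinjlim\nolimits_{\mathcal J}\pi_k\mathcal A'(A)\to\pi_k\mathcal A(A)$$
is bijective for all $k\ge0$.

By Lemma 5.1, any element of the target comes from some $P\to\mathcal A$. It then comes from the afp algebra $\operatorname{Sym}P$. This proves surjectivity.

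Suppose that $x\in\pi_k\mathcal A'(A)$ maps to zero. Lift $x$ to the fibre $F$ of $\mathcal A'\to\mathcal A$, and choose $P\to F$ hitting the lift. Put
$$\mathcal A''=\mathcal A'\otimes_{\operatorname{Sym}P}\mathcal O_X,$$
using the zero map $P\to\mathcal O_X$. Then $\mathcal A'\to\mathcal A''$ is a morphism in $\mathcal J$ that kills $x$. This proves injectivity.

In the two special cases, choose finitely many generators $x_i$ of the $\pi_0A$-algebra $\pi_0\mathcal A'(A)$. Their images in $\pi_0\mathcal A(A)$ satisfy monic polynomials $q_i$ over $\pi_0A$, which can be taken linear in the quotient case. Killing the elements $q_i(x_i)$ as above maps $\mathcal A'$ to an object of the required kind. Such objects therefore form a filtered cofinal subcategory.

Finally, every small filtered $\infty$-category receives a cofinal map from a directed set [HTT, 5.3.1.18]. ∎

*Proof of Corollary B.* For a connective complex $F$, apply the same argument to the filtered $\infty$-category of connective almost perfect complexes over $F$. A class is killed by taking a cofibre. The assertion about discrete sheaves follows by applying $\pi_0$. ∎

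## 6. Proof of Theorem A

We quote one result on 1-stacks.

**Theorem** ([R1, Theorem C], over an affine base). *Let $X=\varprojlim X_\lambda$ be a limit of qcqs algebraic stacks over an affine scheme $S$, with affine transition maps. If $X\to S$ has a property in (PA), or $X$ is a scheme, then the same holds for $X_\lambda$ for all large $\lambda$. This also holds for the properties in (PC) if the $X_\lambda\to S$ are of finite type and the transition maps are closed immersions.*

The next proposition allows us to apply it to higher stacks.

**Proposition 6.1.** *In the classical setting, let $X=\varprojlim X_\lambda$ be a limit of qcqs Artin stacks over a qcqs Artin stack $S$, with affine transition maps. If $X\to S$ is $n$-truncated, with $n\ge1$, then so is $X_\lambda\to S$ for all large $\lambda$.*

*Proof.* Passing to a smooth cover, we may assume that $S$ is affine. A stack is then $n$-truncated over $S$ exactly when it is $n$-truncated.

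Fix an index $\alpha$ and an $m$-hypergroupoid $U^\alpha$ presenting $X_\alpha$. Its pullbacks $U^\lambda$ and $U$ to $X_\lambda$ and $X$ are $m$-hypergroupoids presenting these stacks. They are cartesian over $U^\alpha$.

The stalks of a hypergroupoid are Kan complexes. So its realization is $n$-truncated if and only if $\mu_p$ is an epimorphism of étale sheaves for all $p\ge n+2$. By Lemma 2.2, only the finitely many $p<m+2$ matter. Fix such a $p$, and note that $p\ge3$.

On points with values in any ring, a cartesian map is a covering map of simplicial sets. Since $\partial\Delta^p$ is simply connected,
$$U^\lambda(\partial\Delta^p)=U^\alpha(\partial\Delta^p)\times_{U^\alpha_0}U^\lambda_0,$$
and likewise for $U$. So the maps $\mu_p$ for $U^\lambda$ and $U$ are base changes of the one for $U^\alpha$.

These maps are of finite presentation. Indeed, in any hypergroupoid $\mu_{p-1}$ is of finite type, because its composite with a vertex projection is smooth. Hence $U(\partial\Delta^p)\to U(\Lambda^p_0)\to U_0$ is of finite type. As $U_p\to U_0$ is of finite presentation, so is $\mu_p$.

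By hypothesis, the map $\mu_p$ for $U$ has a section over an affine étale cover of its target. The cover and the section descend to some $U^\lambda$ [EGA, 8.8.2, 8.10.5, 17.7.8], and hence to all later stages. ∎

*Proof of Theorem A.* By Theorem 4.2 there is an affine map $S\to S_0=|W|$ with $W$ degreewise afp. Applying the same theorem to $X\to S_0$ gives
$$X\to Y=|V|\to S_0,$$
with $X\to Y$ affine and $V$ degreewise afp. The map $Y\to S_0$ is afp, by the noetherian criterion on charts.

Put $X_0=Y\times_{S_0}S$, which is afp over $S$. Both $X$ and $X_0$ are affine over $Y$, so $X\to X_0$ is affine. If $f$ is itself affine, take $X_0=S$ instead. Write $X=\operatorname{Spec}_{X_0}\mathcal A$. Proposition 5.2 gives the required system
$$X_\lambda=\operatorname{Spec}_{X_0}\mathcal A_\lambda .$$

(1) In the integral case, use the integral case of Proposition 5.2. If $f_{\rm cl}$ is of finite type, then $\pi_0\mathcal A$ is an algebra of finite type, so some $\pi_0\mathcal A_\lambda\to\pi_0\mathcal A$ is surjective. Replace $X_0$ by this $X_\lambda$, and use the quotient case of Proposition 5.2. If both hypotheses hold, perform the two steps in this order.

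(2) Classical truncation preserves limits and affine morphisms, so we may work in the classical setting. The case of $n$-truncated morphisms with $n\geq1$ is Proposition 6.1.

For the other properties, including 0-truncated (that is, representable), Proposition 6.1 first makes $X_\lambda\to S$ 1-truncated for large $\lambda$. After base change to an affine smooth cover of $S$, the quoted theorem applies.

(3) Argue as in (2), with $\operatorname{Spec}\mathbb Z$ in place of $S$. The results used require no finiteness over the base.

Only finitely many properties are involved, since it suffices to treat the least $n$. So all of them hold simultaneously on a final segment of the index set. ∎

## 7. The theorem fails for $n=\infty$

Work in the classical setting. Define an $\infty$-*hypergroupoid* by requiring only that all horn maps be smooth covers.

**Proposition 7.1.** *There is an $\infty$-hypergroupoid $U$ such that $|U|$ admits no affine morphism to the realization of an $\infty$-hypergroupoid of finite type over $\mathbb Z$.*

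*Proof.* Let $K=\mathbb Q(t_2,t_3,\dots)$, and let $G_i$ be the quadratic twist of $\mathbb Z/3$ by $K(\sqrt{t_i})/K$. Let $U$ be the product over $i\geq2$ of the Dold–Kan simplicial group schemes attached to the complexes $G_i[i]$. The product is finite in each degree. So $U$ is a simplicial finite étale group scheme over $K$, and its horn maps are étale covers.

Suppose that $|U|\to|V|$ is affine, with $V$ an $\infty$-hypergroupoid of finite type over $\mathbb Z$. Over a finite extension $L/K$, the image of the base point lifts to some $y\in V_0(L)$. This point is defined over a finitely generated subfield $L_0\subset L$.

For an algebraically closed field $\Omega$, the space $|V|(\Omega)$ is the Kan complex $V(\Omega)$. An affine morphism has discrete homotopy fibres on $\Omega$-points. So there are Galois-equivariant isomorphisms
$$\pi_i(V(\overline L),y)\cong G_i(\overline L)\qquad(i\ge2).$$

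The map $\pi_i(V(\overline{L_0}),y)\to\pi_i(V(\overline L),y)$ is injective by the Nullstellensatz. The statement "$\pi_i$ has exactly three elements" is first-order with parameters in $L_0$. It therefore also holds over $\overline{L_0}$, by model completeness of algebraically closed fields. So the map is bijective.

Consequently $\operatorname{Gal}(\overline L/L\overline{L_0})$ acts trivially on every $G_i$, and so $\sqrt{t_i}\in L\overline{L_0}$ for all $i$. But for large $r$,
$$L\overline{L_0}\subset\overline{\mathbb Q(t_2,\dots,t_r)}\,(t_{r+1},t_{r+2},\dots),$$
and $t_{r+1}$ is not a square in this field. This is a contradiction. ∎
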